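\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Noncommutative radial multipliers]{Complete boundedness of radial Fourier multipliers in the Stein--Tomas range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a noncommutative decomposition of Calder\'on--Zygmund type that uses radial convolutions and no cubes. Combining it with an energy estimate on light cones, we prove that for $d\geq4$ and $1<p<\frac{2(d+1)}{d+3}$ every radial Fourier multiplier of $L_p(\R^d)$ is completely bounded, and that it acts on the von Neumann algebra of every discrete group with a $d$-dimensional cocycle. We also obtain the weak type $(p,p)$ bound for Bochner--Riesz means at the critical index on quantum tori, and an endpoint local smoothing estimate.
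\end{abstract}

\maketitle

\section{Introduction}

Radial Fourier multipliers are the operators $m(|D|)$ on $\R^d$, where $|D|=\sqrt{-\Delta}$ and $m$ is a bounded function on the half-line. The Bochner--Riesz means are the basic example. For $p$ close to $1$, the $L_p$ boundedness of these operators is expected to depend only on the size of their kernels.

Fix $\varphi\in C_c^\infty(\frac12,2)$ with $\sum_{j\in\Z}\varphi(2^{-j}\lambda)=1$ for $\lambda>0$, and set
\[
K_R(t)=\frac1{2\pi}\int_0^\infty\varphi(\lambda)m(R\lambda)e^{-it\lambda}\dif\lambda,\qquad R>0.
\]
The relevant size condition is
\begin{equation}\label{GS}
[m]_p:=\sup_{R>0}\Big(\int_\R|K_R(t)|^p(1+|t|)^{(d-1)(1-\frac p2)}\dif t\Big)^{\frac1p}<\infty.
\end{equation}
For $d\geq2$ and $1<p<\frac{2d}{d+1}$, Garrig\'os and Seeger \cite{GS} proved that $[m]_p$ is comparable to the norm of $m(|D|)$ on the radial functions of $L_p(\R^d)$. In particular,
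\begin{equation}\label{necessity}
[m]_p\lesssim\|m(|D|)\|_{L_p(\R^d)\to L_p(\R^d)}.
\end{equation}
In this range \eqref{GS} implies $\sup_R\|K_R\|_1<\infty$, so $m$ agrees almost everywhere with a bounded continuous function on $(0,\infty)$. All symbols below are assumed to be bounded on $[0,\infty)$ and continuous on $(0,\infty)$.

In 2011, Heo, Nazarov and Seeger \cite{HNS} proved the converse of \eqref{necessity} for $d\geq4$ and $1<p<\frac{2(d-1)}{d+1}$. For compactly supported symbols, Cladek \cite{Cladek} reached $p<\frac{36}{29}$ when $d=4$, and obtained a restricted type result when $d=3$. The problem is closely tied to local smoothing for the wave equation with no loss of derivatives. The local smoothing theorems of \cite{BD,GWZ}, and the one announced in \cite{OpenAI}, concern scalar functions and allow an $\epsilon$ loss.

In noncommutative harmonic analysis one needs multipliers to be \emph{completely bounded}, that is, bounded on $L_p(\R^d;S_p)$, where $S_p$ is the Schatten class. For $1<p\neq2<\infty$ this is strictly stronger than boundedness \cite{Arhancet,Pisier}, so classical theorems require new proofs. Junge, Mei and Parcet \cite{JMP1,JMP2} established H\"ormander--Mikhlin theorems on group von Neumann algebras. Bochner--Riesz means on quantum tori were introduced by Chen, Xu and Yin \cite{CXY}. Lai proved their sharp $L_p$ estimates in dimension two \cite{Lai1} and, recently, their weak type $(1,1)$ bound at the critical index \cite{Lai2}. Lai and Liu \cite{LL} studied noncommutative local smoothing in dimension two.

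These works lead to the following question. Is the necessary condition \eqref{GS} already sufficient in the noncommutative setting? In particular, is a bounded radial multiplier automatically completely bounded? We answer both questions affirmatively for $d\geq4$ and $1<p<p_d$, where
\[
p_d=\frac{2(d+1)}{d+3},\qquad q_d=p_d'=\frac{2(d+1)}{d-1}
\]
are the Stein--Tomas exponents.

We use one framework for all the algebras under consideration. Let $\mN\subset B(H)$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$, and let $\mD$ be a positive self-adjoint operator on $L_2(\mN)$. We regard the Fourier transform of a radial function as a function of the radius. We call $(\mN,\mD)$ a \emph{radial system of dimension $d$} if it satisfies the following two conditions.
\begin{itemize}
\item \textbf{Convolution condition:} there is a strongly continuous unitary representation $\pi$ of $\R^d$ on $H$ such that, for radial $k\in L_1(\R^d)$ and $f\in\mN\cap L_2(\mN)$,
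\begin{equation}\label{conv}
\widehat k(\mD)f=\int_{\R^d}k(x)\,\pi(x)f\pi(x)^*\dif x=:k*f.
\end{equation}
\item \textbf{Littlewood--Paley condition:} for $a\in C_c^\infty(0,\infty)$, $1<q<\infty$ and finitely supported sequences with $|\epsilon_j|\leq1$,
\begin{equation}\label{LP}
\Big\|\sum_j\epsilon_ja(2^{-j}\mD)f\Big\|_q\leq C_{a,q}\|f\|_q.
\end{equation}
\end{itemize}
The individual operators $\pi(x)f\pi(x)^*$ need not belong to $\mN$. Every trace preserving action of $\R^d$ gives a radial system; this covers operator-valued functions, quantum tori and quantum Euclidean spaces. So does every $d$-dimensional orthogonal cocycle of a discrete group. See Appendix \ref{examples}.

\begin{theorem}\label{main}
Let $d\geq4$ and $1<p<p_d$. For every radial system $(\mN,\mD)$ of dimension $d$,
\[
\|m(\mD)f\|_{L_p(\mN)}\lesssim\big(|m(0)|+[m]_p\big)\|f\|_{L_p(\mN)}.
\]
The same bound holds on $L_{p'}(\mN)$. The implicit constant depends only on $d$, $p$ and the constants in \eqref{LP}.
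\end{theorem}

\begin{corollary}\label{cor}
Let $d\geq4$ and $1<p<p_d$.
\begin{enumerate}[(i)]
\item The norm and the completely bounded norm of $m(|D|)$ on $L_p(\R^d)$ are both comparable to $[m]_p$.
\item The norm of the Schur multiplier with symbol $m(|x-y|)$ on $S_p(L_2(\R^d))$ is comparable to $[m]_p$.
\item If $m(|D|)$ is bounded on $L_p(\R^d)$, then for every discrete group $\Gamma$ and every orthogonal cocycle $\beta:\Gamma\to\R^d$, the map $\lambda(g)\mapsto m(|\beta(g)|)\lambda(g)$ is completely bounded on $L_p(\mathcal L\Gamma)$.
\end{enumerate}
\end{corollary}

Part $(iii)$ does not assume amenability. For free groups, transference from Schur multipliers to Fourier multipliers fails in general \cite{GPPW}, so it cannot be used to deduce $(iii)$ from $(ii)$. Our method also gives two endpoint estimates.

\begin{theorem}\label{endpoint}
Let $(\mN,\mD)$ be a radial system of dimension $d\geq4$.
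\begin{enumerate}[(i)]
\item If $1<p<p_d$ and $\delta=d(\frac1p-\frac12)-\frac12$, then
\[
\sup_{R>0}\big\|(1-\mD^2/R^2)_+^\delta f\big\|_{L_{p,\infty}(\mN)}\lesssim\|f\|_{L_p(\mN)}.
\]
\item If $q_d<q<\infty$ and $\sigma=d(\frac12-\frac1q)-\frac12$, then
\[
\Big(\int_1^2\|e^{it\mD}f\|_{L_q(\mN)}^q\dif t\Big)^{\frac1q}\lesssim\|(1+\mD^2)^{\sigma/2}f\|_{L_q(\mN)}.
\]
\end{enumerate}
\end{theorem}

For $\mN=L_\infty(\R^d)$, part $(i)$ is a theorem of Christ \cite{Christ}, and part $(ii)$ was proved in \cite{HNS} for $q>\frac{2(d-1)}{d-3}$. The range of Theorem \ref{main} is larger than the scalar ranges of \cite{Cladek,HNS} in every dimension $d\geq4$. We do not treat $d=2,3$, nor the exponents $p_d\leq p<\frac{2d}{d+1}$.

The proof in \cite{HNS} rests on stopping times over cubes and on the measure of supports, neither of which is available in a radial system. Our strategy has parallels with two ideas of Lai and Xu \cite{LX}. The first is to refine a noncommutative Calder\'on--Zygmund decomposition by splitting its pieces into a convolution part and a remainder. We perform a similar splitting with a convolved spectral projection, which makes cubes unnecessary and lets us sum over frequencies. The second is their treatment of off-diagonal terms: the kernel is replaced by a positive majorant, one factor is measured by the trace, and the other is bounded in operator norm after it has been integrated. In \cite{LX} that bound comes from Cuculescu's projections. Here the integration takes place on a light cone, and the bound is Lemma \ref{cone}, which is responsible for the Stein--Tomas exponent.

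Several ingredients are borrowed. The reduction to a wave inequality and the use of a gain at large radii follow \cite{HNS}. The $TT^*$ argument on level sets is classical; see \cite{Bourgain} and, for the cone, \cite{LW}. Lemma \ref{cone} uses the conformal multiplier of Morawetz \cite{Morawetz}. Proving operator norm estimates for cocycles inside a larger algebra is a device from \cite{JMP1}.

Section \ref{sec:CZ} contains the decomposition (Theorem \ref{CZ}). In Section \ref{sec:red} we reduce all the results above to one estimate for the wave group (Theorem \ref{wave}), which is proved in Section \ref{sec:proof}. The standard facts that we use, the examples, and the deduction of Corollary \ref{cor} are collected in Appendix \ref{app}.

\medskip
\noindent\textbf{Notation}
\begin{itemize}
\item $n=d-1$, so that $q_d=2+4/n$; and $\jb t=1+|t|$.
\item $\mS=\mN\cap L_1(\mN)$, $|f|^2=f^*f$ and $\Re f=(f+f^*)/2$.
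\item $a$: a fixed function in $C_c^\infty(\frac14,4)$ with $0\leq a\leq1$ and $a=1$ on $[\frac12,2]$.
\item $U_t=a(\mD)e^{it\mD}$, and $k_t$ is the kernel of $a(|D|)e^{it|D|}$.
\item $P_r=e^{-r\mD}$, and $h_r$ is the Poisson kernel, so that $P_rf=h_r*f$.
\item $\widetilde\mN=L_\infty(\R,\jb t^n\mathrm dt)\bar\otimes\mN$, with the tensor trace.
\end{itemize}

\section{Noncommutative Calder\'on--Zygmund decomposition}\label{sec:CZ}

We first record the properties of the convolutions \eqref{conv}, which take the place of dyadic conditional expectations. We then construct the decomposition.

\subsection{Radial convolutions}

The map $f\mapsto k*f$ is normal on $B(H)$, so it preserves $\mN$. It is positive if $k\geq0$, and $(k*f)^*=\bar k*f^*$. Since $\mD$ is self-adjoint,
\[
\tau\big(g\,(k*f)\big)=\tau\big((k*g)\,f\big).
\]
By duality and interpolation, $\|k*f\|_q\leq\|k\|_1\|f\|_q$ for $1\leq q\leq\infty$. In particular, $(P_r)_{r>0}$ is a symmetric semigroup of unital, positive, trace preserving maps. Moreover,
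\begin{equation}\label{envelope}
\big|\tau\big(g\,(k*f)\big)\big|\leq\tau\big(g\,(|k|*f)\big),\qquad f,g\in\mS_+,
\end{equation}
because $\Re(ck)\leq|k|$ for every unimodular constant $c$. Condition \eqref{conv} is preserved when $\mD$ is replaced by a positive multiple of itself.

For $f\in\mN$ and a unit vector $\eta\in H$, put $F(x)=\pi(x)^*f\pi(x)\eta$. Then $\|F(x)\|_H\leq\|f\|_\infty$, and for radial $k,\omega\in L_1(\R^d)$,
\begin{equation}\label{transfer}
\big\langle(\omega*|k*f|^2)\eta,\eta\big\rangle=\int_{\R^d}\omega(x)\,\|k*F(x)\|_H^2\dif x.
\end{equation}
The same identity holds with $k*{}$ omitted on both sides. Thus weighted $L_2$ estimates for $H$-valued functions yield operator inequalities in $\mN$.

We will use the standard consequence of the asymptotics of Bessel functions
\begin{equation}\label{kernel}
|k_t(x)|\leq C_N\jb t^{-n/2}\jb{|x|-|t|}^{-N},\qquad N\geq1,
\end{equation}
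which holds for any amplitude in $C_c^\infty(0,\infty)$ in place of $a$. It gives, for $\rho\geq1$,
\begin{equation}\label{tail}
\|k_t\|_1\lesssim\jb t^{n/2},\qquad\int_{||x|-|t||\geq\rho}|k_t(x)|\dif x\lesssim\jb t^{n/2}\rho^{-n}.
\end{equation}

\begin{lemma}\label{local}
Let $f\in\mN$ and $\rho\geq1$.
\begin{enumerate}[(i)]
\item If $|t|\leq\rho$, then $P_\rho|U_tf|^2\lesssim P_\rho|f|^2$.
\item For every $t\in\R$, $\|P_\rho|U_tf|^2\|_\infty\lesssim(1+|t|/\rho)^n\|f\|_\infty^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{transfer} we have to estimate $\int h_\rho\|k_t*F\|_H^2$.

$(i)$ Write $k_t=k'+k''$ with $k'=k_t\chi_{\{|x|\leq2\rho\}}$. By \eqref{kernel}, $|k''(x)|\lesssim\jb x^{-3d}$, and hence $\widehat{k'}$ is uniformly bounded. The weight $h_\rho$ is comparable to a constant on each cube of side $5\rho$. Tiling $\R^d$ by cubes of side $\rho$ and using Plancherel's theorem for each of them, we get $\int h_\rho\|k'*F\|_H^2\lesssim\int h_\rho\|F\|_H^2$. For the other part, $\|k''*F\|_H^2\lesssim|k''|*\|F\|_H^2$ and $|k''|*h_\rho\lesssim h_\rho$.

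$(ii)$ Let $\|f\|_\infty=1$, $R\geq1$ and $F_0=F\chi_{\{||y|-|t||\leq2R\}}$. Plancherel's theorem gives $\int\|k_t*F_0\|_H^2\lesssim R(R+|t|)^n$. For $|x|\leq R$, \eqref{tail} gives $\|k_t*(F-F_0)(x)\|_H\lesssim\jb t^{n/2}R^{-n}$. Thus the mean of $\|k_t*F\|_H^2$ over $\{|x|\leq R\}$ is $O((1+|t|/R)^n)$. Take $R=2^l\rho$ and sum over $l\geq0$ with the weights $2^{-l}$.
\end{proof}

\subsection{The decomposition}

In the classical stopping time construction, one selects the cubes on which the average of a positive function is much larger than an earlier average. The following theorem is our substitute. The constant $16$ does not depend on the ratio $\Lambda$ of the two scales, and this will be essential.

\begin{theorem}\label{CZ}
Let $1<\gamma<\infty$, let $L\geq1$ be an integer and put $\Lambda=2^L$. For every $w\in\mS_+$ there are positive elements $b_r\in L_\gamma(\mN)$, $r\in2^\Z$, such that
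\[
P_{2r}w\leq16P_{2\Lambda r}w+P_rb_r\quad\text{and}\quad\sum_{r\in2^\Z}\|b_r\|_\gamma^\gamma\leq C_\gamma L\|w\|_\gamma^\gamma.
\]
\end{theorem}

\begin{proof}
Fix $r$ and set $Q=P_{(\Lambda-1)r}$, $x=P_rw$ and $y=Qx=P_{\Lambda r}w$. For $k\in\Z$ define
\[
e_k=\chi_{[2^k,2^{k+1})}(x),\quad\zeta_k=\chi_{(2^{k-1},\infty)}(y),\quad\widetilde\zeta_k=Q(\zeta_k),\quad\zeta_k^0=1-\widetilde\zeta_k=Q(\zeta_k^\perp).
\]
We split $e_k$ into a convolution part and a remainder, $e_k=e_k\widetilde\zeta_k+e_k\zeta_k^0$. Since $0\leq\widetilde\zeta_k\leq1$,
\[
e_k=|e_k|^2\leq2\widetilde\zeta_ke_k\widetilde\zeta_k+2z_k\leq2\widetilde\zeta_k+2z_k,\qquad z_k:=\zeta_k^0e_k\zeta_k^0.
\]
We have $x\leq\sum_k2^{k+1}e_k$ and $\sum_k2^k\zeta_k\leq4y$. Therefore
\[
x\leq16Qy+b_r,\qquad b_r:=4\sum_k2^kz_k.
\]
These series converge in norm, because their terms vanish for large $k$. Applying $P_r$ gives the first assertion.

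For the second assertion it suffices to prove
\begin{equation}\label{drop}
\|b_r\|_\gamma^\gamma\leq C_\gamma\big(\tau(x^\gamma)-\tau(y^\gamma)\big),
\end{equation}
since the right side telescopes along each of the $L$ geometric progressions of ratio $\Lambda$ in $2^\Z$.

As $0\leq z_k\leq1$, we have $\sum_{k<l}2^kz_k\leq2^l$. By Chebyshev's inequality,
\[
\tau\big(\chi_{(2^{l+3},\infty)}(b_r)\big)\leq2^{-l}\sum_{k\geq l}2^k\tau(z_k).
\]
Multiplying by $2^{l\gamma}$ and summing over $l$, we obtain
\begin{equation}\label{bsum}
\|b_r\|_\gamma^\gamma\lesssim\sum_k2^{k\gamma}\tau(z_k)\leq\sum_k\tau\big(x^\gamma e_kQ(\zeta_k^\perp)\big).
\end{equation}
The bilinear form $(\phi_1,\phi_2)\mapsto\tau\big(x\phi_1(x)Q(\phi_2(y))\big)$ is nonnegative on pairs of nonnegative functions and separately normal. It is therefore given by a finite positive measure $\mu$ on $(0,\infty)\times[0,\infty)$. In the coordinates $(u,v)$, the properties of $Q$ give
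\[
\int u^{\gamma-1}\dif\mu=\tau(x^\gamma),\quad\int v^{\gamma-1}\dif\mu=\tau\big(Q(x)y^{\gamma-1}\big)=\tau(y^\gamma),\quad\int\frac{v^\gamma}u\dif\mu\leq\tau(y^\gamma).
\]
The function $\Phi(u,v)=u^\gamma-\gamma uv^{\gamma-1}+(\gamma-1)v^\gamma$ is nonnegative and homogeneous, and it vanishes only when $u=v$. Hence $\Phi(u,v)\geq c_\gamma u^\gamma$ for $v\leq u/2$. The right side of \eqref{bsum} is thus at most
\[
\int_{v\leq u/2}u^{\gamma-1}\dif\mu\leq c_\gamma^{-1}\int\frac{\Phi(u,v)}u\dif\mu\leq c_\gamma^{-1}\big(\tau(x^\gamma)-\tau(y^\gamma)\big).
\]
This proves \eqref{drop}.
\end{proof}

The decomposition will be applied through the following square function estimate.

\begin{lemma}\label{sum}
Let $2<q<\infty$, $\Lambda=2^L$ and $r_{i,j}=2^{-j}\Lambda^i$. Let $v_j^i\in L_q(\mN)$, where $i\geq0$ and $j$ runs over a finite subset of $\Z$. Suppose that $v_j^0=a(2^{-j}\mD)v_j^0$, and set
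\[
X_i=\Big(\sum_j\big\|P_{r_{i,j}}|v_j^i|^2\big\|_{q/2}^{q/2}\Big)^{\frac2q},\qquad Y_i=\Big\|\sum_jP_{2r_{i+1,j}}|v_j^i-v_j^{i+1}|^2\Big\|_{q/2}.
\]
Then
\[
\Big\|\sum_j|v_j^0|^2\Big\|_{q/2}\lesssim L\sum_{i\geq0}32^i(X_i+Y_i).
\]
\end{lemma}

\begin{proof}
We may assume that the right side is finite. Let $\gamma=(q/2)'$, take $w\in\mS_+$ with $\|w\|_\gamma\leq1$, and put
\[
N_i=\sum_j\tau\big(|v_j^i|^2P_{2r_{i,j}}w\big).
\]
The kernel of $a(2^{-j}|D|)$ is bounded in modulus by $Ch_{2r_{0,j}}$. Hence \eqref{CS} gives $|v_j^0|^2\lesssim P_{2r_{0,j}}|v_j^0|^2$, and it suffices to estimate $N_0$.

Apply Theorem \ref{CZ} with $r=r_{i,j}$. Using $|v_j^i|^2\leq2|v_j^{i+1}|^2+2|v_j^i-v_j^{i+1}|^2$ and H\"older's inequality, we get
\begin{align*}
N_i&\leq16\sum_j\tau\big(|v_j^i|^2P_{2r_{i+1,j}}w\big)+\sum_j\tau\big(b_{r_{i,j}}P_{r_{i,j}}|v_j^i|^2\big)\\
&\leq32N_{i+1}+32Y_i+CLX_i.
\end{align*}
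Each of the finitely many terms of $N_i$ is at most $X_i$, so $32^iN_i\to0$. Iteration completes the proof.
\end{proof}

\section{Two reductions}\label{sec:red}

Throughout this section $d\geq4$. We assume that, for all $q_d<q<\infty$ and all pairs $(\mN,\mD)$ satisfying \eqref{conv},
\begin{equation}\label{W}
\int_\R\|U_tf\|_q^q\,\jb t^{n(1-\frac q2)}\dif t\leq C_{d,q}\|f\|_q^q,
\end{equation}
and we deduce Theorems \ref{main} and \ref{endpoint}.

\textbf{Step 1.} We show that averaging $|U_tf|^2$ improves \eqref{W} by a power of the scale.

\begin{lemma}\label{gain}
Assume \eqref{W}. For $q_d<q<\infty$ there is $0<\epsilon\leq1/q$, depending only on $d$ and $q$, such that for all $\rho\geq1$,
\[
\Big(\int_{\jb t\geq\rho}\big\|P_\rho|U_tf|^2\big\|_{q/2}^{q/2}\,\jb t^{n(1-\frac q2)}\dif t\Big)^{\frac1q}\lesssim\rho^{-\epsilon}\|f\|_q.
\]
\end{lemma}

\begin{proof}
Fix $q_d<q_1<q$ and consider the bilinear map
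\[
\mathcal B(g,f)(t)=\chi_{\{\jb t\geq\rho\}}\jb t^{-n}P_\rho\big((U_{-t}g)(U_tf)\big).
\]
By \eqref{W} and H\"older's inequality, it maps $L_{q_1}(\mN)\times L_{q_1}(\mN)$ to $L_{q_1/2}(\widetilde\mN)$ with norm $O(1)$. Since $U_{-t}f^*=(U_tf)^*$, Lemma \ref{local} $(ii)$ and polarization show that it maps $\mN\times\mN$ to $\widetilde\mN$ with norm $O(\rho^{-n})$. Complex interpolation gives $\|\mathcal B(f^*,f)\|_{q/2}\lesssim\rho^{-n(1-q_1/q)}\|f\|_q^2$, as required.
\end{proof}

\textbf{Step 2.} We now combine the dyadic frequencies.

\begin{lemma}\label{reduction}
Estimate \eqref{W} implies Theorems \ref{main} and \ref{endpoint}.
\end{lemma}

\begin{proof}
Given $q>q_d$, take $\epsilon$ from Lemma \ref{gain} and fix $\Lambda=2^L$ with $\Lambda^{2\epsilon}\geq64$. Write $U_t^j$ for the operator $U_t$ associated with $2^{-j}\mD$.

\emph{Theorem \ref{main}.} Let $q=p'$, $[m]_p\leq1$ and $f\in\mS$. By duality it suffices to prove the $L_q$ bound. The projection onto $\ker\mD$ is the strong limit of $P_r$ as $r\to\infty$, so it is contractive on $L_q(\mN)$. We may therefore assume that $m(0)=0$. Put $f_j=a(2^{-j}\mD)f$ and
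\[
v_j^i=\int_{\jb t\geq\Lambda^i}K_{2^j}(t)\,U_t^jf_j\dif t.
\]
By Fourier inversion $v_j^0=\varphi(2^{-j}\mD)m(\mD)f$, so $\sum_jv_j^0=m(\mD)f$ in $L_2(\mN)$. It is enough to bound finite sums over $j$ uniformly. We estimate the quantities in Lemma \ref{sum}.

The expression $\|P_r|g|^2\|_{q/2}^{1/2}$ is a seminorm in $g$, being the supremum of $\|g(P_rw)^{1/2}\|_2$ over positive $w$ in the unit ball of $L_{(q/2)'}(\mN)$. The weights in \eqref{GS} and \eqref{W} are dual to each other. Hence the inequalities of Minkowski and H\"older, together with Lemma \ref{gain} for $2^{-j}\mD$, give
\[
\big\|P_{r_{i,j}}|v_j^i|^2\big\|_{q/2}\lesssim\Lambda^{-2\epsilon i}\|f_j\|_q^2.
\]
By \eqref{LP1}, $X_i\lesssim64^{-i}\|f\|_q^2$.

Since $n(\frac q2-1)>2$, H\"older's inequality also gives $\int_{\jb t\geq\rho}|K_{2^j}(t)|\dif t\lesssim\rho^{-1/q}\leq\rho^{-\epsilon}$. The difference $v_j^i-v_j^{i+1}$ involves only $\Lambda^i\leq\jb t<\Lambda^{i+1}$. So \eqref{CS} and Lemma \ref{local} $(i)$ yield
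\[
P_{2r_{i+1,j}}|v_j^i-v_j^{i+1}|^2\lesssim\Lambda^{-2\epsilon i}P_{2r_{i+1,j}}|f_j|^2.
\]
By \eqref{maximal} and \eqref{LP1}, $Y_i\lesssim64^{-i}\|f\|_q^2$.

Lemma \ref{sum} now shows that $\|\sum_j|v_j^0|^2\|_{q/2}\lesssim\|f\|_q^2$. Replacing $(m,f)$ by $(\overline m,f^*)$ gives the same bound for the adjoints of the $v_j^0$. The theorem follows from \eqref{LP2}.

\emph{Theorem \ref{endpoint} $(i)$.} By duality, \eqref{W} says that
\[
Sg=\int_\R\jb t^{n/2}U_tg(t)\dif t
\]
is bounded from $L_p(\widetilde\mN)$ to $L_p(\mN)$ for $1<p<p_d$. By real interpolation it is bounded from $L_{p,\infty}(\widetilde\mN)$ to $L_{p,\infty}(\mN)$ in the same range. These bounds use only \eqref{conv}, so we may take $R=1$.

Write $(1-\lambda^2)_+^\delta=m_0(\lambda)+m_1(\lambda)$, where $m_0(|\xi|)\in C_c^\infty(\R^d)$ and $m_1$ is supported in $[\frac12,2]$. Then $m_0(\mD)$ is bounded on $L_p(\mN)$. The one-dimensional Fourier transform of $m_1$ is $O(\jb t^{-1-\delta})$, so
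\[
m_1(\mD)f=S(\kappa\otimes f),\qquad|\kappa(t)|\lesssim\jb t^{-\frac n2-1-\delta}=\jb t^{-\frac dp}.
\]
Thus $\kappa\in L_{p,\infty}(\R,\jb t^n\mathrm dt)$. Fubini's theorem, applied to the spectral distribution of $|f|$, gives $\|\kappa\otimes f\|_{p,\infty}\leq\|\kappa\|_{p,\infty}\|f\|_p$, and the assertion follows.

\emph{Theorem \ref{endpoint} $(ii)$.} Let $f=(1+\mD^2)^{-\sigma/2}g$ with $g\in\mS$. The low frequency part of the operator has a uniformly integrable kernel for $1\leq t\leq2$. It remains to bound finite sums of
\[
v_j(t)=e^{it\mD}\varphi(2^{-j}\mD)f=2^{-j\sigma}U^j_{2^jt}g_j,\qquad j\geq0,
\]
where $g_j=2^{j\sigma}\varphi(2^{-j}\mD)f$ satisfies $\|g_j\|_q\lesssim\|a(2^{-j}\mD)g\|_q$. For each $t$, apply Lemma \ref{sum} with $v_j^i=v_j(t)$ if $\Lambda^i\leq2^j$, and $v_j^i=0$ otherwise. At most $L$ indices $j$ contribute to $Y_i$, so $Y_i\leq LX_i$. Since $\sigma q=n(\frac q2-1)-1$, a change of variables, Lemma \ref{gain} and \eqref{LP1} give
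\[
\|X_i\|_{L_{q/2}([1,2])}\lesssim64^{-i}\Big(\sum_j\|g_j\|_q^q\Big)^{\frac2q}\lesssim64^{-i}\|g\|_q^2.
\]
The adjoints are treated in the same way, and \eqref{LP2} concludes the proof.
\end{proof}

We are left with the following statement.

\begin{theorem}\label{wave}
Let $d\geq4$ and $q_d<q<\infty$. Then \eqref{W} holds for every pair $(\mN,\mD)$ satisfying \eqref{conv}.
\end{theorem}

\section{The proof of Theorem \ref{wave}}\label{sec:proof}

By \eqref{tail} and the identity $(U_tf)^*=U_{-t}f^*$, we only need to consider $t\geq1$. Fix $f\in\mS$ with $\|f\|_\infty\leq1$, and let $0<\alpha\leq1$ and $T>1$. Define
\[
u_t=t^{-n/2}\Re U_tf,\qquad e_t=\chi_{(\alpha,\infty)}(u_t),\qquad\nu=\int_1^T\tau(e_t)\,t^n\dif t,
\]
and put $e_t=0$ for $t\notin[1,T]$. The number $\nu$ is finite by Chebyshev's inequality. We claim that, uniformly in $T$,
\begin{equation}\label{level}
\nu\lesssim\alpha^{-q_d}\log(2/\alpha)\|f\|_2^2.
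\end{equation}

Assume this for the moment. By \eqref{tail}, the operator $f\mapsto(t^{-n/2}U_tf)_{t\geq1}$ is bounded from $\mN$ to $\widetilde\mN$. Apply \eqref{level} to $\pm f$ and $\pm if$, where $f$ is a projection of finite trace. This shows that the operator is of restricted weak type $(q_1,q_1)$ for every $q_1>q_d$. A positive element is an integral of its spectral projections and $L_{q_1,\infty}$ is normable, so the operator maps $L_{q_1,1}(\mN)$ to $L_{q_1,\infty}(\widetilde\mN)$. Real interpolation with the $L_\infty$ bound gives \eqref{W}.

To prove \eqref{level}, put $\rho_0=\alpha^{-4/n}$, $I_l=[l\rho_0,(l+1)\rho_0)$ and
\[
G=\sum_{l\geq0}G_l,\qquad G_l=\int_{I_l}t^{n/2}U_{-t}e_t\dif t.
\]
Then
\begin{equation}\label{pairing}
\alpha\nu\leq\int_1^T\tau(e_tu_t)\,t^n\dif t=\Re\tau(G^*f)\leq\|G\|_2\|f\|_2.
\end{equation}
Separating $G_0$ and expanding the square, we have $\|G\|_2^2\leq6\Sigma_{\mathrm d}+4\Sigma_{\mathrm{off}}$, where
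\[
\Sigma_{\mathrm d}=\sum_{l\geq0}\|G_l\|_2^2,\qquad\Sigma_{\mathrm{off}}=\sum_{1\leq l'\leq l-2}|\tau(G_l^*G_{l'})|.
\]
We will show that
\begin{align}
\Sigma_{\mathrm d}&\leq\rho_0\nu,\label{diag}\\
\Sigma_{\mathrm{off}}&\lesssim\alpha^{-2}\rho_0^{1-\frac n2}\log(2\rho_0)\,\nu.\label{off}
\end{align}
Since $\alpha^{-2}\rho_0^{-n/2}=1$, these give $\|G\|_2^2\lesssim\alpha^{-4/n}\log(2/\alpha)\nu$. Together with \eqref{pairing}, this proves \eqref{level}.

\subsection{Estimate for the diagonal part \eqref{diag}}
Each $U_{-t}$ is a contraction on $L_2(\mN)$. By the Cauchy--Schwarz inequality,
\[
\|G_l\|_2^2\leq\rho_0\int_{I_l}\tau(e_t)\,t^n\dif t.
\]
Summing over $l$ gives \eqref{diag}.

\subsection{Estimate for the off-diagonal part \eqref{off}}
For $r,t>0$ and $\rho\geq1$ set
\[
\omega_r(x)=\jb{|x|-r}^{-d-1},\qquad J(t,\rho)=\{s\in(0,t):\rho\leq\min(s,t-s)\leq2\rho\}.
\]
The function $\omega_{t-s}(x)$ is concentrated near the backward light cone with vertex $(0,t)$. The operator norm bound that we need is the following; its proof is given afterwards.

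\begin{lemma}\label{cone}
For $f\in\mN$, $\rho\geq1$ and $t\geq2\rho$,
\[
\Big\|\int_{J(t,\rho)}\omega_{t-s}*|U_{\pm s}f|^2\dif s\Big\|_\infty\lesssim t^n\rho\log(2\rho)\,\|f\|_\infty^2.
\]
\end{lemma}

If $s\in I_{l'}$ and $t\in I_l$ with $1\leq l'\leq l-2$, then $\min(s,t-s)\geq\rho_0$. The operator $U_tU_{-s}$ equals $a^2(\mD)e^{i(t-s)\mD}$, and by \eqref{kernel} its kernel is bounded in modulus by $C(t-s)^{-n/2}\omega_{t-s}$. Hence \eqref{envelope} gives
\begin{equation}\label{offB}
\Sigma_{\mathrm{off}}\lesssim\int_1^Tt^{n/2}\tau(e_tB_t)\dif t\leq\int_1^Tt^{n/2}\tau(e_t)\|B_t\|_\infty\dif t,
\end{equation}
where
\[
B_t=\int_{\min(s,t-s)\geq\rho_0}s^{n/2}(t-s)^{-n/2}\,\omega_{t-s}*e_s\dif s.
\]
By functional calculus,
\[
e_s\leq\alpha^{-2}u_s^2\leq\alpha^{-2}s^{-n}\big(|U_sf|^2+|U_{-s}f^*|^2\big).
\]
Cover the domain of integration by the sets $J(t,\rho)$ with $\rho=2^k\rho_0$, $k\geq0$. On $J(t,\rho)$ we have $s(t-s)\geq t\rho/2$. Therefore Lemma \ref{cone} yields
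\[
\|B_t\|_\infty\lesssim\alpha^{-2}\sum_{\rho=2^k\rho_0}(t\rho)^{-n/2}\,t^n\rho\log(2\rho)\lesssim\alpha^{-2}t^{n/2}\rho_0^{1-\frac n2}\log(2\rho_0).
\]
The series converges because $n\geq3$. Substituting into \eqref{offB} proves \eqref{off}.

It remains to prove Lemma \ref{cone}. We begin with an energy inequality of Morawetz type, in which $r=|x|$ and $\partial_\pm=\partial_s\pm\partial_r$.

\begin{lemma}\label{flux}
Let $v(x,s)$ be a smooth $H$-valued solution of $\partial_s^2v=\Delta v$ on $\R^d\times\R$, $d\geq4$. Regard $\psi(r,s)=r^{n/2}v(r\,\cdot,s)$ as an element of $L_2(S^n;H)$. Then, for $t>0$,
\begin{multline*}
\int_0^ts(t-s)\|(\partial_-\psi)(t-s,s)\|^2\dif s\\
\lesssim\int_{|x|<t}(t^2-|x|^2)\Big(\|\nabla_{x,s}v(x,0)\|_H^2+\frac{\|v(x,0)\|_H^2}{|x|^2}\Big)\dif x.
\end{multline*}
\end{lemma}

\begin{proof}
Let $\Omega=-\Delta_{S^n}+\frac{n(n-2)}4$. The wave equation reads $\partial_+\partial_-\psi=-r^{-2}\Omega\psi$. Put $V=\langle\Omega\psi,\psi\rangle$, $g_\pm=t^2-(s\pm r)^2$ and
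\[
E_\pm=g_\mp\|\partial_\mp\psi\|^2+g_\pm r^{-2}V.
\]
Since $\partial_\pm g_\mp=0$ and $\partial_\pm\|\partial_\mp\psi\|^2=-r^{-2}\partial_\mp V$, we have
\[
\partial_+E_++\partial_-E_-=V\big(\partial_+(g_+r^{-2})+\partial_-(g_-r^{-2})\big)=V\Big(-\frac{8s}{r^2}+\frac{2(g_--g_+)}{r^3}\Big)=0.
\]
Integrate over the triangle $r,s\geq0$, $r+s\leq t$. The side $r=0$ contributes nothing, because $E_\pm=O(r^{n-2})$. Thus
\[
2\int_0^tE_+(t-s,s)\dif s=\int_0^t(E_++E_-)(r,0)\dif r.
\]
On the left, $g_+=0$ and $g_-=4s(t-s)$. On the right, $g_\pm=t^2-r^2$. Expressing $\psi$ in terms of $v$ gives the result.
\end{proof}

\subsubsection{The proof of Lemma \ref{cone}}
Since $k_{-s}=\overline{k_s}$, passing to the conjugate Hilbert space reduces the minus sign to the plus sign. By \eqref{transfer}, we have to show that
\begin{equation}\label{thick}
\int_{J(t,\rho)}\int_{\R^d}\omega_{t-s}(x)\|k_s*F(x)\|_H^2\dif x\dif s\lesssim t^n\rho\log(2\rho)
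\end{equation}
for measurable $F:\R^d\to H$ with $\|F(x)\|_H\leq1$. We first prove the corresponding estimate on the cone itself. For $1\leq\rho\leq t$, let $J^*=\{s\in(0,t):\rho/2\leq\min(s,t-s)\leq4\rho\}$. We claim that
\begin{equation}\label{thin}
\int_{J^*}\int_{|x|=t-s}\|k_s*F(x)\|_H^2\dif\varsigma(x)\dif s\lesssim t^n\rho\log(2\rho),
\end{equation}
where $\varsigma$ is surface measure. Note that $|J^*|\leq8\rho$ and that $s(t-s)\leq4t\rho$ on $J^*$.

If $|x|=t-s$, the triangle inequality gives
\[
\big||y|-t\big|\leq\big||x-y|-s\big|+2\min(s,t-s).
\]
By \eqref{tail}, the part of $F$ on $\{||y|-t|>10\rho\}$ therefore contributes to \eqref{thin} at most $C\rho(t\rho)^n\rho^{-2n}\lesssim t^n$. So we may assume that $F$ is supported in $\{||y|-t|\leq10\rho\}$. Define
\[
\widetilde F(y)=\frac{F(y)}{|y|^2-t^2+it},\qquad v(\cdot,s)=|D|^{-1}a(|D|)e^{is|D|}\widetilde F.
\]
With $\Theta(u)=\jb u^{-1}\jb{u/\rho}^{-1}$, we have
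\begin{equation}\label{Ftilde}
\|\widetilde F(y)\|_H\lesssim t^{-1}\Theta(|y|-t),\qquad\|\widetilde F\|_{L_2(\R^d;H)}^2\lesssim t^{n-2}.
\end{equation}

Fix $x$ with $r=|x|=t-s$ and write $z=x-y$. Then
\[
|y|^2-t^2=(|z|^2-s^2)-2x\cdot z-2sr.
\]
Multiplication by $z$ corresponds to $i\nabla_\xi$ on the Fourier side. Hence the Fourier transform of $z\mapsto(|y|^2-t^2+it)k_s(z)$ is $e^{is\lambda}$ times
\[
2s\Big(\frac{x\cdot\xi}\lambda-r\Big)a-2i\frac{x\cdot\xi}\lambda a'+ita-a''-\frac n\lambda a'-is\Big(2a'+\frac n\lambda a\Big),
\]
where $\lambda=|\xi|$ and $a=a(\lambda)$. Applied to $\widetilde F$ and evaluated at $x$, the first term gives $2isr\,\partial_-v(x,s)$. Let $\psi$ be as in Lemma \ref{flux}, so that $\partial_-v=r^{-n/2}\partial_-\psi+\frac n{2r}v$. We conclude that
\begin{equation}\label{split}
k_s*F(x)=2is\,r^{1-\frac n2}(\partial_-\psi)(r,s)\Big(\frac xr\Big)+\sum_lc_l(x,s)\big(\phi_l(D)e^{is|D|}\widetilde F\big)(x).
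\end{equation}
Here the sum is finite, the $\phi_l\in C_c^\infty(\R^d)$ depend only on $a$ and $d$, and $|c_l(x,s)|\lesssim t$.

For any $\Psi\in L_2(\R^d;H)$ we have $\|\phi_l(D)\Psi\|_H^2\lesssim\jb\cdot^{-d-1}*\|\Psi\|_H^2$ pointwise. The integral of $\jb{x-y}^{-d-1}$ over any sphere is $O(1)$, so the integral of $\|\phi_l(D)\Psi\|_H^2$ over any sphere is $O(\|\Psi\|_2^2)$. By \eqref{Ftilde}, the sum in \eqref{split} contributes at most $C\rho\,t^2\,t^{n-2}$ to \eqref{thin}.

The first term in \eqref{split} contributes at most
\begin{equation}\label{mainterm}
Ct\rho\int_0^ts(t-s)\|(\partial_-\psi)(t-s,s)\|^2\dif s.
\end{equation}
The functions $v(\cdot,0)$ and $\nabla_{x,s}v(\cdot,0)$ are convolutions of $\widetilde F$ with fixed Schwartz functions, and $\Theta(u)\leq\jb{u-u'}^2\Theta(u')$. So they satisfy the pointwise bound in \eqref{Ftilde}. By Lemma \ref{flux}, \eqref{mainterm} is at most a constant times
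\[
t\rho\int_0^t(t^2-r^2)\,t^{-2}\Theta(t-r)^2(r^n+r^{n-2})\dif r\lesssim t^n\rho\int_0^\infty u\,\Theta(u)^2\dif u\lesssim t^n\rho\log(2\rho).
\]
This proves \eqref{thin}.

Finally, write $|x|=t+u-s$ in \eqref{thick}, so that $\omega_{t-s}(x)=\jb u^{-d-1}$. If $|u|\leq\rho/2$ and $s\in J(t,\rho)$, then $\rho/2\leq\min(s,t+u-s)\leq4\rho$. We apply \eqref{thin} with $t+u$ in place of $t$ and integrate in $u$. For $|u|>\rho/2$ we use $\|k_s*F(x)\|_H^2\lesssim s^n$. Since $t-s\geq\rho$, this range contributes at most
\[
C\int_{J(t,\rho)}s^n(t-s)^n\rho^{-d}\dif s\lesssim t^n.
\]
This proves \eqref{thick}, and with it Lemma \ref{cone} and Theorem \ref{wave}. \qed

\appendix
\section{Noncommutative $L_p$ spaces}\label{app}

\subsection{Basic inequalities}
The space $L_q(\mN)$ has the norm $\|f\|_q=\tau(|f|^q)^{1/q}$, and the Lorentz spaces are defined through the distribution function $\alpha\mapsto\tau(\chi_{(\alpha,\infty)}(|f|))$. H\"older's inequality, duality, and real and complex interpolation hold as in the commutative case \cite{PX}. For a scalar function $\kappa$ and operators $g_t$, the Cauchy--Schwarz inequality applied to vectors gives
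\begin{equation}\label{CS}
\Big|\int\kappa(t)g_t\dif t\Big|^2\leq\|\kappa\|_1\int|\kappa(t)|\,|g_t|^2\dif t.
\end{equation}

\subsection{Maximal and square function estimates}
The maximal theorem of Junge and Xu \cite{JX} applies to the symmetric semigroup $(P_r)$. It states that for $1<\gamma<\infty$ and positive $w\in L_\gamma(\mN)$, there is $W$ with $P_rw\leq W$ for all $r>0$ and $\|W\|_\gamma\leq C_\gamma\|w\|_\gamma$. By duality, for $2<q<\infty$, $g_j\geq0$ and arbitrary $r_j>0$,
\begin{equation}\label{maximal}
\Big\|\sum_jP_{r_j}g_j\Big\|_{q/2}\lesssim\Big\|\sum_jg_j\Big\|_{q/2}.
\end{equation}

Let $2\leq q<\infty$ and let $\epsilon_j$ be independent random signs. The noncommutative Khintchine inequality (see \cite{PX}) states that
\[
\mathbb E\Big\|\sum_j\epsilon_jv_j\Big\|_q\approx\Big\|\sum_j|v_j|^2\Big\|_{q/2}^{1/2}+\Big\|\sum_j|v_j^*|^2\Big\|_{q/2}^{1/2}.
\]
Write $a_j=a(2^{-j}\mD)$. By \eqref{LP} and the superadditivity of $g\mapsto\tau(g^{q/2})$ on positive operators,
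\begin{equation}\label{LP1}
\Big(\sum_j\|a_jf\|_q^q\Big)^{\frac2q}\leq\Big\|\sum_j|a_jf|^2\Big\|_{q/2}\lesssim\|f\|_q^2.
\end{equation}
If $v_j=a_jv_j$, then $\sum_jv_j=\mathbb E\big[(\sum_j\epsilon_ja_j)(\sum_l\epsilon_lv_l)\big]$, and hence
\begin{equation}\label{LP2}
\Big\|\sum_jv_j\Big\|_q^2\lesssim\Big\|\sum_j|v_j|^2\Big\|_{q/2}+\Big\|\sum_j|v_j^*|^2\Big\|_{q/2}.
\end{equation}

\subsection{Examples of radial systems}\label{examples}

\emph{Actions.} A weak-$*$ continuous trace preserving action of $\R^d$ on $\mN$ is implemented by a unitary representation $\pi(x)=e^{ix\cdot A}$ on $H=L_2(\mN)$. Then \eqref{conv} holds with $\mD=|A|$. The symbols $\sum_j\epsilon_ja(2^{-j}|\xi|)$ have integrable kernels and satisfy Mikhlin's condition of every order, uniformly. Since $L_q(\mN)$ is a UMD space \cite{PX}, they are uniformly bounded multipliers of $L_q(\R^d;L_q(\mN))$ \cite{Zimmermann}. Transference \cite{CW} gives \eqref{LP}, with constants independent of $\mN$.

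\emph{Cocycles.} Let $\Gamma$ be a discrete group, $\theta:\Gamma\to O(d)$ a homomorphism, and $\beta:\Gamma\to\R^d$ a map with $\beta(gg')=\beta(g)+\theta_g\beta(g')$. Let $\mathcal L\Gamma\subset B(\ell_2(\Gamma))$ be generated by the left regular representation $\lambda$, and define
\[
\mD\lambda(g)=|\beta(g)|\lambda(g),\qquad\pi(x)\delta_h=e^{ix\cdot\beta(h^{-1})}\delta_h.
\]
Then $\pi(x)\lambda(g)\pi(x)^*\delta_h=e^{ix\cdot\xi}\delta_{gh}$ with $\xi=\theta_{h^{-1}}\beta(g^{-1})$. Since $|\xi|=|\beta(g)|$, \eqref{conv} follows. By \cite{JMP1,JMP2}, a radial symbol satisfying Mikhlin's condition of every order defines, through $\beta$, a completely bounded multiplier of $L_q(\mathcal L\Gamma)$, $1<q<\infty$, with norm controlled by its Mikhlin constants. Thus \eqref{LP} holds uniformly for $\mathcal L\Gamma$ and its matrix amplifications.

\begin{proof}[Proof of Corollary \ref{cor}]
For $(i)$, apply Theorem \ref{main} to the translation action on $L_\infty(\R^d)\bar\otimes B(\ell_2)$ and use \eqref{necessity}. For $(iii)$, use \eqref{necessity} and apply the theorem to the matrix amplifications of $\mathcal L\Gamma$. For the upper bound in $(ii)$, let $\R^d$ act on $B(L_2(\R^d))$ by conjugation with modulations, so that $\mD$ multiplies kernels by $|x-y|$. In $(i)$ and $(ii)$ the operator $\mD$ is injective, so $m(0)$ plays no role.

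For the lower bound in $(ii)$, suppose that the Schur multiplier has norm one. Over a nonatomic measure space, the norm and the completely bounded norm of a Schur multiplier coincide \cite{LS}. Hence, for $m_R=a(\cdot/R)m$, the continuous symbol $m_R(|x-y|)$ has completely bounded norm $O(1)$, uniformly in $R$. On an amenable group this norm equals the completely bounded norm of the corresponding Fourier multiplier \cite{CS}. So \eqref{necessity} gives $[m_R]_p\lesssim1$. The symbols $m$ and $m_R$ have the same function $K_R$, and therefore $[m]_p\lesssim1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Arhancet} C. Arhancet, \emph{Unconditionality, Fourier multipliers and Schur multipliers}, Colloq. Math. \textbf{127} (2012).

\bibitem{Bourgain} J. Bourgain, \emph{On $\Lambda(p)$-subsets of squares}, Israel J. Math. \textbf{67} (1989).

\bibitem{BD} J. Bourgain and C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. \textbf{182} (2015).

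\bibitem{CS} M. Caspers and M. de la Salle, \emph{Schur and Fourier multipliers of an amenable group acting on non-commutative $L^p$-spaces}, Trans. Amer. Math. Soc. \textbf{367} (2015).

\bibitem{CXY} Z. Chen, Q. Xu and Z. Yin, \emph{Harmonic analysis on quantum tori}, Comm. Math. Phys. \textbf{322} (2013).

\bibitem{Christ} M. Christ, \emph{Weak type endpoint bounds for Bochner--Riesz multipliers}, Rev. Mat. Iberoamericana \textbf{3} (1987).

\bibitem{Cladek} L. Cladek, \emph{Radial Fourier multipliers in $\R^3$ and $\R^4$}, Anal. PDE \textbf{11} (2018).

\bibitem{CW} R. Coifman and G. Weiss, \emph{Transference methods in analysis}, CBMS Regional Conference Series \textbf{31}, Amer. Math. Soc., 1977.

\bibitem{GS} G. Garrig\'os and A. Seeger, \emph{Characterizations of Hankel multipliers}, Math. Ann. \textbf{342} (2008).

\bibitem{GPPW} A. Gonz\'alez-P\'erez, J. Parcet, J. P\'erez Garc\'ia and S. Wang, \emph{Radial Schur multipliers on trees and the failure of Fourier--Schur transference}, arXiv:2610.15881.

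\bibitem{GWZ} L. Guth, H. Wang and R. Zhang, \emph{A sharp square function estimate for the cone in $\R^3$}, Ann. of Math. \textbf{192} (2020).

\bibitem{HNS} Y. Heo, F. Nazarov and A. Seeger, \emph{Radial Fourier multipliers in high dimensions}, Acta Math. \textbf{206} (2011).

\bibitem{JMP1} M. Junge, T. Mei and J. Parcet, \emph{Smooth Fourier multipliers on group von Neumann algebras}, Geom. Funct. Anal. \textbf{24} (2014).

\bibitem{JMP2} M. Junge, T. Mei and J. Parcet, \emph{Noncommutative Riesz transforms---dimension free bounds and Fourier multipliers}, J. Eur. Math. Soc. \textbf{20} (2018).

\bibitem{JX} M. Junge and Q. Xu, \emph{Noncommutative maximal ergodic theorems}, J. Amer. Math. Soc. \textbf{20} (2007).

\bibitem{LW} I. \L aba and T. Wolff, \emph{A local smoothing estimate in higher dimensions}, J. Anal. Math. \textbf{88} (2002).

\bibitem{LS} V. Lafforgue and M. de la Salle, \emph{Noncommutative $L^p$-spaces without the completely bounded approximation property}, Duke Math. J. \textbf{160} (2011).

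\bibitem{Lai1} X. Lai, \emph{Sharp estimates of noncommutative Bochner--Riesz means on two-dimensional quantum tori}, Comm. Math. Phys. \textbf{390} (2022).

\bibitem{Lai2} X. Lai, \emph{Weak type $(1,1)$ boundedness of Bochner--Riesz means at the critical index on quantum tori}, arXiv:2610.03107.

\bibitem{LL} X. Lai and S. Liu, \emph{Two-dimensional local smoothing in noncommutative spaces and its applications}, arXiv:2611.30520.

\bibitem{LX} X. Lai and L. Xu, \emph{Noncommutative weak type $(1,1)$ estimates for Calder\'on--Zygmund operators with a class of $L_1$-integral conditions}, arXiv preprint, December 2025.

\bibitem{Morawetz} C. Morawetz, \emph{The limiting amplitude principle}, Comm. Pure Appl. Math. \textbf{15} (1962).

\bibitem{OpenAI} OpenAI, \emph{Critical local smoothing for the three-dimensional wave equation}, preprint, github.com/openai/math, 2026.

\bibitem{Pisier} G. Pisier, \emph{Non-commutative vector valued $L_p$-spaces and completely $p$-summing maps}, Ast\'erisque \textbf{247} (1998).

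\bibitem{PX} G. Pisier and Q. Xu, \emph{Non-commutative $L^p$-spaces}, Handbook of the geometry of Banach spaces, Vol. 2, North-Holland, 2003.

\bibitem{Zimmermann} F. Zimmermann, \emph{On vector-valued Fourier multiplier theorems}, Studia Math. \textbf{93} (1989).

\end{thebibliography}

\end{document}
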